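\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{remark}
\newtheorem{ex}[lem]{Example}

\newcommand{\A}{\mathbb A}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Fl}{\mathbb F_\ell}
\newcommand{\G}{\mathcal G}
\newcommand{\R}{\mathcal R}
\newcommand{\B}{\mathcal B}
\newcommand{\Oo}{\mathcal O}
\newcommand{\et}{\textup{\'et}}
\newcommand{\Let}{L_{\et,\A^1}}
\newcommand{\Lm}{L_{\mathrm{mot}}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\KMW}{K^{\mathrm{MW}}}

\title{Unstable \'etale motives of rational varieties}
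\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an unstable Suslin--Voevodsky theorem: for a smooth $\A^1$-connected complex variety $X$, for instance a smooth proper rational variety, the space of complex points of the \'etale motivic localization of $X$ has the same homology and homotopy with finite coefficients as $X(\C)$. These motivic spaces need not be nilpotent. The main new input is a structure theorem for strongly $\A^1$-invariant sheaves of groups over a non-real field of characteristic zero: each is an extension of a birational sheaf by a locally nilpotent one. In particular, the $\A^1$-fundamental group of every smooth $\A^1$-connected variety over such a field is locally nilpotent. We deduce that, over an algebraically closed field of characteristic zero, every connected \'etale motivic space has a canonical covering which is rigid on geometric points.
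\end{abstract}

\tableofcontents

\section{Introduction}

Suslin and Voevodsky showed that the homology with finite coefficients of a complex variety can be computed from algebraic simplices in its symmetric powers \cite{SV}. The reason is rigidity: torsion objects that are $\A^1$-invariant and satisfy \'etale descent cannot vary in families. Bachmann proved rigidity for sheaves of spectra \cite{Bac21}, and Mattis proved the following unstable version. Here an \emph{\'etale motivic space} is an $\A^1$-invariant \'etale hypersheaf of anima on smooth schemes.

\begin{thm*}[\cite{Mat25}]
Let $k$ be a perfect field of finite cohomological dimension and exponential characteristic $e$, and let $\ell\ne e$ be a prime. Let $Y$ be a pointed \'etale motivic space which is either $4$-connective, or the \'etale sheafification of a nilpotent, $2$-effective, $\Z[1/e]$-local motivic space. Then $Y$ is $\ell$-adically pulled back from the small \'etale site of $k$.
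\end{thm*}

Neither class contains a smooth projective variety of positive dimension. Moreover, already the rational surface $\Pp^1\times\Pp^1-\{\mathrm{pt}\}$ is not nilpotent (Example \ref{ex}), so lowering the numerical bounds would not be enough to reach it. Our main theorem treats all $\A^1$-connected varieties. Write $\Let$ for the localization onto \'etale motivic spaces.

\begin{introthm}\label{A}
Let $k$ be an algebraically closed field of characteristic zero, $X$ a smooth $\A^1$-connected $k$-variety, and $Y=\Let X$. For every prime $\ell$ there is a canonical isomorphism
\[
H^*_{\et}(X,\Fl)\cong H^*(Y(k),\Fl).
\]
If $k=\C$, the natural map $Y(\C)\to X(\C)$ to the analytic space is an isomorphism on homology and on homotopy with finite coefficients.
\end{introthm}

This applies to all smooth proper retract rational varieties, which are $\A^1$-connected \cite{AM}. For $X=\Pp^1$ it says that $Y(k)$ is $\ell$-adically a $2$-sphere. In \cite{Mat25} the corresponding sheaves are identified after two suspensions.

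\subsection*{Fundamental groups of $\A^1$-connected varieties}

What replaces nilpotence in the proof is a general property of the usual (Nisnevich) $\A^1$-homotopy sheaves. A field is \emph{non-real} if $-1$ is a sum of squares in it.

\begin{introthm}\label{B}
Let $k$ be a non-real field of characteristic zero and $X$ a pointed smooth $\A^1$-connected $k$-variety. For every field $F/k$, the group $\pi_1^{\A^1}(X)(F)$ is a filtered union of nilpotent normal subgroups, each of which acts nilpotently on all $\pi_i^{\A^1}(X)(F)$. If $F$ is algebraically closed, this group is divisible and its torsion is central.
\end{introthm}

The $\A^1$-van Kampen theorem presents such groups as amalgamated sums of strongly $\A^1$-invariant sheaves \cite{AM}. Theorem \ref{B} shows that they nevertheless contain no nonabelian free subgroup. This is false over $\mathbb R$ (Example \ref{ex}). We deduce Theorem \ref{B} from the following statement, in which a sheaf is called \emph{birational} if it inverts dense open immersions.

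\begin{introthm}\label{C}
Let $k$ be a non-real field of characteristic zero. Every strongly $\A^1$-invariant sheaf of groups $\G$ fits into a functorial exact sequence
\[
1\to\R\to\G\to\G^b\to1
\]
with $\G^b$ birational, such that for every field $F/k$ the following holds.
\begin{enumerate}
\item $\R(F)$ is a filtered union of nilpotent normal subgroups of $\G(F)$. If $\G$ is the fundamental sheaf of a motivic space, each of these acts nilpotently on the $F$-points of the higher homotopy sheaves.
\item If $F$ is algebraically closed, the subgroups in (1) can be chosen divisible. In particular $\R(F)$ is divisible with central torsion.
\end{enumerate}
\end{introthm}

\subsection*{Rigidity for connected \'etale motivic spaces}

An \'etale motivic space is in particular a Nisnevich motivic space, so Theorem \ref{C} applies to its Nisnevich fundamental sheaf. The birational quotient turns out to be the only obstruction to rigidity on geometric points.

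\begin{introthm}\label{D}
Let $k$ be an algebraically closed field of characteristic zero and $Y$ a pointed connected \'etale motivic space. There is a canonical Galois covering $\widetilde Y\to Y$ by a connected \'etale motivic space, such that for every algebraically closed field $K/k$ and every prime $\ell$:
\begin{enumerate}
\item the subgroup $\pi_1\widetilde Y(K)$ of $\pi_1Y(K)$ is $\R(K)$;
\item $\widetilde Y(k)\to\widetilde Y(K)$ is an isomorphism on $\Fl$-homology;
\item $H^*_{\et}(\widetilde Y,\Fl)\to H^*(\widetilde Y(k),\Fl)$ is an isomorphism.
\end{enumerate}
\end{introthm}

Here $H^n_{\et}(\widetilde Y,\Fl)$ is the group of homotopy classes of maps to the \'etale sheaf $K(\Fl,n)$.

\subsection*{Related work and limitations}

Nilpotent motivic spaces were studied by Asok--Fasel--Hopkins \cite{AFH}. Our phrase ``locally nilpotent'' has its group-theoretic meaning, which differs from theirs. Du \cite{Du2} and Asok \cite{Aso} recently proved that $\pi_1^{\A^1}(\Sigma\Gm^{\wedge n})$ is nilpotent; see also \cite{Du1} for the category of strongly invariant sheaves. They exploit the fact that pointed functions of two units factor through $\KMW_2$, and Du uses it to kill commutators with a repeated argument. Lemma \ref{Gm} uses the same mechanism, which goes back to G.~W.~Whitehead \cite{Whi}. The passage from there to arbitrary $\G$ is what is new here.

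The sheaf $\G^b$ is an analog of the birational $\A^1$-components of \cite{AM}. Its construction is a nonabelian version, in degree zero, of Levine's moving lemma and description of the zeroth slice \cite{Lev}. Proposition \ref{suslin} uses Suslin's rigidity argument \cite{Sus}. A comparison in the spirit of Theorem \ref{A}, for classifying spaces of algebraic groups, appears in Morel's work on the Friedlander--Milnor conjecture \cite{Mor11}.

Theorem \ref{D} concerns geometric points in characteristic zero. It does not contain the theorem of \cite{Mat25}, which is \'etale local and allows positive characteristic. We do not prove Theorem \ref{A} with the Nisnevich localization $\Lm$ in place of $\Let$, nor for rationally connected varieties that are not $\A^1$-connected.

\subsection*{Linear outline}

Section \ref{s2} collects the results we use. In Section \ref{s3} we construct $\G^b$, and in Section \ref{s4} we prove Theorems \ref{C} and \ref{B}. Theorem \ref{D} is proved in Section \ref{s5} and Theorem \ref{A} in Section \ref{s6}.

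\subsection*{Notation}

The base field $k$ always has characteristic zero. Presheaves on smooth $k$-schemes are extended by filtered colimits to limits of smooth schemes with affine transition maps. We abbreviate strongly (resp.\ strictly) $\A^1$-invariant Nisnevich sheaves to \emph{strong} (resp.\ \emph{strict}) sheaves. The letter $\G$ denotes a strong sheaf of groups, and $\G_{-1}(F)$ is the kernel of evaluation at $1$ on $\G(\mathbb G_{m,F})$.

\section{Preliminaries}\label{s2}

\subsection{Strong sheaves}

We use the following results of Morel \cite{Mor12}; see also \cite{Bac24}. For a pointed motivic space, $\pi_1$ is strong and $\pi_i$ is strict for $i\ge2$. Strict sheaves are closed under cokernels and filtered colimits. Strong sheaves are unramified: for $T$ connected and essentially smooth, $\G(T)$ is the subgroup of $\G(k(T))$ of elements regular at all points of codimension one.

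We have $H^1_{\mathrm{Nis}}(T,\G)=*$ if $T=\A^1_F$, or if $T$ is essentially smooth and semilocal. In the second case, Gabber's presentation lemma \cite[Theorem 3.1.1]{CTHK} shows that any torsor is pulled back from a torsor on $\A^1_S$, with $S$ semilocal, which is trivial outside a closed subset finite over $S$. That torsor is constant along $\A^1$, and some section of $\A^1_S$ misses the subset.

\begin{lem}\label{glue}
Let $T$ be as in the previous paragraph, $D\subset T$ closed, and $W\to T$ a Nisnevich neighborhood of $D$ or a limit of such. Then
\[
\G(W-D)=\G(T-D)\cdot\G(W)=\G(W)\cdot\G(T-D).
\]
An element of $\G(T-D)$ extends to $T$ if its pullback extends to $W$.
\end{lem}
\begin{proof}
An element of $\G(W-D)$ glues the trivial torsors on $T-D$ and $W$ to a torsor on $T$, which is trivial. The last claim is the sheaf property.
\end{proof}

\subsection{Functions of units}

The free strong sheaf of groups on $\Gm\wedge\Gm$ is $\KMW_2$, with universal map $(u,v)\mapsto[u][v]$ \cite[Theorems 3.37 and 6.40]{Mor12}. So if $\psi\in\G(\mathbb G_{m,F}^2)$ is trivial whenever one variable equals $1$, then $\psi(u,v)$ is the image of $[u][v]$ under a homomorphism.

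Recall from \cite[\S3.1]{Mor12} that $[u][u]=[-1][u]=[u][-1]$, that $[u^a]$ is a multiple of $[u]$ by an element of the central subring $\KMW_0$, and that $[u^2]=h[u]$, where $h=1+\langle-1\rangle$. In particular $h[-1]=0$. Hence $[w^a][w^b]=0$ for every square $w$ and all $a,b\in\Z$.

Let $\gamma,\gamma'\in\G_{-1}(F)$. Applying this to $\gamma(v)^{-1}\gamma(u)^{-1}\gamma(uv)$ and to $[\gamma(u),\gamma'(v)]$, we obtain, for every nonzero square $w$ in an extension of $F$,
\begin{equation}\label{sq}
\gamma(w^n)=\gamma(w)^n,\qquad[\gamma(w),\gamma'(w)]=1.
\end{equation}
In particular, if $\gamma$ has finite order, then its pullback along $s\mapsto s^m$ is trivial for all sufficiently divisible $m$.

\begin{lem}\label{Gm}
Let $k$ be non-real. There is an integer $c$, depending only on $k$, such that $\G_{-1}(F)$ is nilpotent of class at most $c$ for all $\G$ and $F$. If $\sqrt{-1}\in k$, one can take $c=2$.
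\end{lem}
\begin{proof}
An iterated commutator of $c+1$ elements of $\G_{-1}(F)$ has the form $\phi(t,\dots,t)$, where $\phi\in\G(\mathbb G_{m,F}^{c+1})$ is trivial whenever one variable equals $1$. We can apply $[t][t]=[-1][t]$ to any two variables, treating the others as parameters. Thus $\phi(t,\dots,t)=\phi(-1,\dots,-1,t)$. If $-1$ is a square, then $[-1][-1]=0$, and $c=2$ works.

In general, let $P_n$ be the free strong sheaf on $\Gm^{\wedge n}$ and $\rho_n\in P_n(k)$ the symbol of $(-1,\dots,-1)$. It suffices to show $\rho_c=1$ for some $c$. For $n\ge2$, the group $P_n(k)$ is generated by symbols, has class at most $3$, and has abelianization $\KMW_n(k)$ \cite[Theorem 2.3 and Corollary 3.4]{Du2}. As $k$ is non-real, $[-1]^m=0$ in $\KMW_m(k)$ for some $m\ge2$. Appending $m$ entries $-1$ defines a homomorphism $\theta\colon P_m(k)\to P_{2m}(k)$. It is zero on abelianizations, and $\rho_m$ is a product of commutators. So $\rho_{2m}=\theta(\rho_m)$ lies in the second derived subgroup, which is trivial.
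\end{proof}

Theorems \ref{A} and \ref{D} only use the case $\sqrt{-1}\in k$.

\subsection{Locally nilpotent groups and rationalization}

We use the following standard facts \cite{Hal,Rob}.
\begin{itemize}
\item[(G1)] (Fitting) The product of normal subgroups of classes $a$ and $b$ has class at most $a+b$.
\item[(G2)] If $H$ is a subgroup of a locally nilpotent group, the elements having a positive power in $H$ form a subgroup.
\item[(G3)] A nilpotent group generated by divisible subgroups is divisible, and its torsion is central. A nilpotent action of a divisible group on a torsion abelian group is trivial.
\end{itemize}

Call a pointed connected anima $W$ \emph{Fitting} if $\pi_1W$ is a filtered union of normal subgroups whose associated coverings of $W$ are nilpotent. Let $L_\Q$ be the localization whose local objects are those on which the power maps of all loop spaces are equivalences. It commutes with filtered colimits and, for sheaves, with stalks. On nilpotent objects it is the usual rationalization; cf.\ \cite{Mat24}. So for $W$ Fitting, it rationalizes all homotopy groups.

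Write $tW$ for the base component of the fiber of $W\to L_\Q W$. For $i\ge1$ there is a natural central extension
\begin{equation}\label{tors}
0\to\pi_{i+1}W\otimes\Q/\Z\to\pi_i\,tW\to(\pi_iW)_{\tors}\to1.
\end{equation}

Suppose that the normal subgroups can be chosen divisible. Then the fiber is connected. By (G3), all $\pi_i\,tW$ are abelian, and $\pi_1W$ acts trivially on them. Moreover,
\begin{equation}\label{hom}
H_*(tW,\Fl)\xrightarrow{\ \sim\ }H_*(W,\Fl).
\end{equation}
Indeed, we may assume $W$ nilpotent. Then $L_\Q W$ is $\Fl$-acyclic and its fundamental group acts trivially on $H_*(tW,\Fl)$, so the Serre spectral sequence applies.

\section{The birational quotient}\label{s3}

For a local essentially smooth scheme $T$, let $\Delta_T$ be the semilocalization of $\A^1_T$ at the closed points of $T\times\{0,1\}$. For $a,b\in\G(T)$, write $a\sim b$ if there is $g\in\G(\Delta_T)$ with $g(0)=a$ and $g(1)=b$. This is congruence modulo a normal subgroup $R(T)$. It is preserved by arbitrary morphisms of local schemes and by homomorphisms of sheaves.

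\begin{lem}\label{aff}
Let $W\subset\A^n_F$ be open, $h\in\G(W)$ and $z\in W(F)$. Then $h\sim h(z)$ over every local ring of $W$. Moreover, $\G(F)/R(F)\cong\G(F(t))/R(F(t))$.
\end{lem}
\begin{proof}
Use $(y,\lambda)\mapsto h((1-\lambda)y+\lambda z)$. This also gives surjectivity in the second claim. Injectivity follows by specializing $t$ to a general element of $F$.
\end{proof}

\begin{prop}\label{move}
Let $T=\Spec\Oo_{X,x}$, with $X$ smooth and connected, and let $F=k(X)$. Then $\G(T)/R(T)\to\G(F)/R(F)$ is bijective.
\end{prop}
\begin{proof}
Replacing $k$ by a subfield of $\Oo_{X,x}$, we may assume that $x$ is a closed point of an affine variety $X$ of dimension $n\ge1$. Let $g\in\G(\Delta_F)$. It is defined outside a closed subset $D\subset X\times\A^1$ that contains neither $X\times\{0\}$ nor $X\times\{1\}$. Let $Z\subsetneq X$ be the union of $\{x\}$ and the fibers of $D$ over $0$ and $1$.

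A general linear projection $\pi\colon X\to\A^n$ is finite, is \'etale at $x$, and satisfies
\[
k(y)=k(x),\qquad Z\cap\pi^{-1}(y)=\{x\},\qquad\text{where }y=\pi(x).
\]
For the last condition, note that the directions of the lines joining a geometric point of $x$ to $Z$ form a set of dimension less than $n$.

Put $T'=\Spec\Oo_{\A^n,y}$. The base change of $D$ to $\Delta_{T'}$ is finite over $\Delta_{T'}$, and its closed points are among $(x,0)$ and $(x,1)$. It therefore equals $D\cap\Delta_T$. By Nakayama's lemma it maps isomorphically onto a closed subscheme $D'\subset\Delta_{T'}$. It is open and closed in the preimage of $D'$ in $\Delta_T$ and contains all closed points of this preimage, so the two agree. Thus $\Delta_T\to\Delta_{T'}$ is a limit of Nisnevich neighborhoods of $D'$. Lemma \ref{glue} gives
\[
g=\pi^*h\cdot a,\qquad h\in\G(\Delta_{T'}-D'),\quad a\in\G(\Delta_T).
\]
Choose $z\in\A^n(k)$ such that $h$ is defined at $(z,0)$ and $(z,1)$.

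For surjectivity, take $g$ constant along $\A^1$. By Lemma \ref{aff} we have $g(0)\sim h(z,0)\,a(0)$ over $F$, and the right-hand side lies in $\G(T)$.

For injectivity, suppose that $g(0),g(1)\in\G(T)$. Then $\pi^*h(i)\in\G(T)$ for $i=0,1$. Applying the last claim of Lemma \ref{glue} over $i$, we get $h(i)\in\G(T')$. Now Lemma \ref{aff} gives
\[
h(0)\sim h(z,0)\sim h(z,1)\sim h(1)\quad\text{in }\G(T').
\]
Since $a(0)\sim a(1)$, we conclude that $g(0)\sim g(1)$ in $\G(T)$.
\end{proof}

For $X$ smooth and connected, set $\G^b(X)=\G(k(X))/R(k(X))$. Given $X'\to X$ sending the generic point to $x$, define the restriction map by representing a class in $\G(\Oo_{X,x})$. By Proposition \ref{move} this is well defined. It is compatible with composition, since we may choose the representative at the most special point involved.

Thus $\G^b$ is a birational sheaf, and $\G\to\G^b$ is surjective on local rings. Let $\R$ be its kernel. Then
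\begin{equation}\label{Rdef}
\R(F)=R(F),\qquad\R(X)=\G(X)\cap\R(k(X)),\qquad\G^b(F(t))=\G^b(F).
\end{equation}
The presheaf of groupoids $X\mapsto B(\G^b(X))$, extended by products to disconnected $X$, inverts dense open immersions. Hence it satisfies Nisnevich excision, and it is $\A^1$-invariant by \eqref{Rdef}. So $B\G^b$ is a motivic space, and $H^1_{\mathrm{Nis}}(X,\G^b)=*$ for all smooth $X$.

\begin{cor}\label{var}
If $X$ is a pointed smooth $\A^1$-connected variety and $\G=\pi_1^{\A^1}(X)$, then $\G^b=1$.
\end{cor}
\begin{proof}
The map $\Lm X\to B\G\to B\G^b$ classifies a $\G^b$-torsor on $X$, so it is nullhomotopic. It induces the epimorphism $\G\to\G^b$ on fundamental sheaves.
\end{proof}

\section{Nilpotence}\label{s4}

Let $k$ be non-real and $c$ as in Lemma \ref{Gm}. For an open subset $U\subset\A^1_F$ containing $0$, let $N_U$ be the kernel of evaluation at $0$ on $\G(U)$.

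\begin{prop}\label{NU}
If $\A^1_F-U$ has degree $d$, then $N_U$ is nilpotent of class at most $cd$.
\end{prop}
\begin{proof}
We use induction on $d$, over all fields at once. For $d=0$ the group is trivial.

Suppose first that $\A^1-U$ contains a rational point $x$. Put $U'=U\cup\{x\}$ and $U''=\A^1-\{x\}$. By Lemma \ref{glue}, after normalizing the two factors at $0$, we have
\begin{equation}\label{fac}
N_U=N_{U'}\cdot N_{U''}.
\end{equation}
We now separate the variables. In $\G(U'\times U'')$, let $N_1$ and $N_2$ be the kernels of restriction to $\{0\}\times U''$ and to $U'\times\{0\}$. The group $N_1$ embeds into $N_{U'}$ taken over the function field of $U''$, so it has class at most $c(d-1)$. Similarly, $N_2$ embeds into $\G_{-1}$ of the function field of $U'$, so it has class at most $c$. Both subgroups are normal, so $N_1N_2$ has class at most $cd$ by (G1). Restriction along the diagonal $U\to U'\times U''$ maps $N_1N_2$ onto $N_U$, by \eqref{fac}. This settles the first case.

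In general, let $g$ be an iterated commutator of $cd+1$ elements of $N_U$, and let $x\in\A^1-U$. By the first case, $g$ becomes trivial over $F(x)$. The map $\A^1_{F(x)}\to\A^1_F$ is, near the tautological point, a Nisnevich neighborhood of $x$. So $g$ is regular at $x$. Hence $g$ extends to $\A^1_F$, and it is constant with value $g(0)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
(1) By definition, $\R(F)$ is the filtered union of the images of $N_U$ under evaluation at $1$, over all $U$ containing $0$ and $1$. These images are normal in $\G(F)$, and they are nilpotent by Proposition \ref{NU}.

Suppose that $\G=\pi_1Y$, and let $M=\pi_iY$ with $i\ge2$. The sheaf $M\rtimes\G$ is strong, being the fundamental sheaf of $Y^{S^{i-1}}$. For $g\in N_U$ and $m\in M(F)$, the commutator $[g,m]$ lies in the group $N_U$ formed for $M\rtimes\G$. So Proposition \ref{NU} gives
\begin{equation}\label{act}
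(g_0-1)\cdots(g_{cd}-1)\,m=0\qquad\text{for all }g_j\in N_U.
\end{equation}

(2) Let $F$ be algebraically closed. By \eqref{fac} and Lemma \ref{aff}, $\R(F)$ is the subgroup generated by the values $\gamma(u)$, for $\gamma\in\G_{-1}(F)$ and $u\in F^\times$. For each $u$ choose compatible roots $u^{1/n}$, and put
\[
D_u=\bigcup_n\,\{\gamma(u^{1/n!}):\gamma\in\G_{-1}(F)\}.
\]
This is an increasing union of normal subgroups of $\G(F)$. It is abelian and divisible by \eqref{sq}. It acts nilpotently on $M(F)$, since the bound in \eqref{act} for $d=1$ does not depend on $n$.

By (G1), applied in $M(F)\rtimes\G(F)$, finite products of the $D_u$ are nilpotent and act nilpotently on $M(F)$. By (G3) they are divisible with central torsion. They exhaust $\R(F)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Combine Theorem \ref{C} with Corollary \ref{var}.
\end{proof}

\begin{ex}\label{ex}
Let $X=\Pp^1\times\Pp^1-\{(\infty,\infty)\}$. The cover by $\A^1\times\Pp^1$ and $\Pp^1\times\A^1$ shows that $X\simeq\Sigma\Gm\vee\Sigma\Gm$.

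Let $\mathcal U_n$ be the sheaf of unitriangular $n\times n$ matrices with $(i,j)$-entry in $K^M_{j-i}\otimes\Q$. It is an iterated central extension of rational strict sheaves with transfers, so $B\mathcal U_n$ is an \'etale motivic space. The pointed maps
\[
a(u)=1+\{u\}e_{12},\qquad b(u)=1+\{u\}\sum_{i\ge2}e_{i,i+1}
\]
define a map $X\to B\mathcal U_n$. The iterated commutator of $a(u_1),b(u_2),\dots,b(u_{n-1})$ has $(1,n)$-entry $\pm\{u_1,\dots,u_{n-1}\}$. This is nonzero for algebraically independent $u_i\in\C$. So over $\C$, neither $\Lm X$ nor $\Let X$ has nilpotent fundamental group.

Over $\mathbb R$, the two loops given by $-1\in\Gm(\mathbb R)$ generate a free group, as real realization shows.
\end{ex}

\section{Proof of the rigidity theorem}\label{s5}

In this section $k$ is algebraically closed and $Y$ is a pointed connected \'etale motivic space. We write $\pi_i$ for its \emph{Nisnevich} homotopy sheaves and put $\G=\pi_1$.

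By passing to filtered colimits, it suffices to consider fields of finite transcendence degree over $k$. Cohomological dimensions are then bounded. So $Y$ restricts to a Postnikov-complete \'etale sheaf on these fields and on curves over them; cf.\ \cite[\S2.4]{Mat25}.

By a \emph{closed valuation ring} we mean a valuation ring $V\supset k$ with algebraically closed fraction field $K$. We allow $V=K$. By resolution of singularities, $V$ is a filtered union of local rings of smooth varieties. As $V$ is strictly henselian, it is also the colimit of their henselizations and of their strict henselizations. Hence $Y(V)$ is connected, strong sheaves inject from $V$ to $K$, and $\R(V)=\G(V)\cap\R(K)$.

Let $T$ be the spectrum of a field or of a closed valuation ring, or an open subset of the affine line over a field. Then $\pi_i(Y(T))=\pi_i(T)$ for $i\ge1$. In the last case this holds because strict sheaves have no higher Nisnevich cohomology on $T$. Let $Y^\circ(T)$ be the covering of the base component of $Y(T)$ with fundamental group $\R(T)$. Its homotopy groups embed into those at the generic point, so it is Fitting by Theorem \ref{C}. We put
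\[
A(T)=t\,Y^\circ(T).
\]

\subsection{Valuation rings}

\begin{lem}\label{root}
Let $O$ be $\kappa[s]_{(s)}$ or its henselization, for a field $\kappa/k$, and let $E$ be its fraction field. Let $g=a\cdot\gamma(s)\in\R(E)$, with $a\in\G(O)$ and $\gamma\in\G_{-1}(\kappa)$. If $g^n\in\G(O)$ for some $n\ge1$, then $\gamma$ has finite order.
\end{lem}
\begin{proof}
We have $\gamma(s)\in\R(E)$ by Lemma \ref{aff}, so $a\in\R(O)$. Apply (G2) to the subgroup $\R(O)$ of the locally nilpotent group $\R(E)$. It shows that $\gamma(s)^m\in\G(O)$ for some $m\ge1$. Then $\gamma^m$ extends to $\A^1_\kappa$, so it is trivial.
\end{proof}

\begin{lem}\label{val}
Let $V$ be a closed valuation ring with fraction field $K$. Then $\pi_iA(V)\to\pi_iA(K)$ is injective for all $i$, and $A(V)\to Y^\circ(V)$ is an isomorphism on $\Fl$-homology.
\end{lem}
\begin{proof}
The first claim follows from \eqref{tors}, since the sheaves $\pi_{i+1}\otimes\Q/\Z$ are strict.

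For the second, we show that $g\in\R(K)$ lies in $\R(V)$ as soon as $g^n$ does. The divisible subgroups of Theorem \ref{C}(2) then meet $\R(V)$ in divisible subgroups, and \eqref{hom} applies.

By resolution of singularities there is a local ring $O\subset V$ of a smooth variety, and a part $s_1,\dots,s_r$ of a regular system of parameters, such that
\[
g\in\R(O[1/s_1\cdots s_r]),\qquad g^n\in\G(O).
\]
The henselization of $O$ along $s_j=0$ is that of $\kappa_j[s_j]_{(s_j)}$, where $\kappa_j$ is the residue field. Over it, Lemma \ref{glue} lets us write $g=a_j\gamma_j(s_j)$ with $a_j$ regular. By Lemma \ref{root}, $\gamma_j$ has finite order. By \eqref{sq}, $\gamma_j(s_j)$ becomes trivial after adjoining an $m$-th root of $s_j$, for a suitable $m$ independent of $j$.

Thus $g$ is regular in codimension one on the regular local ring $O[s_1^{1/m},\dots,s_r^{1/m}]$, which is contained in $V$. So $g\in\G(V)\cap\R(K)=\R(V)$.
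\end{proof}

In particular, $\pi_iA(K)\to\pi_iA(K')$ is injective for every extension $K'/K$ of algebraically closed fields. To see this, choose a valuation ring of $K'$ that contains $K$ and has residue field $K$.

\subsection{Descent over the rational function field}

Let $K$ be algebraically closed, $F=K(t)$ and $\Gamma=\operatorname{Gal}(\bar F/F)$. On the small \'etale site of $F$, let $Z\to Y$ be the covering with stalk $Y^\circ(\bar F)$. Let $\mathcal A$ be the fiber of $Z\to L_\Q Z$; its stalk is $A(\bar F)$.

\begin{lem}\label{inv}
For $i\ge1$ we have $(\pi_iA(\bar F))^\Gamma=\pi_iA(K)$.
\end{lem}
\begin{proof}
\textbf{Step 1:} invariant classes come from $\pi_iA(F)$. The map $\G^b(F)=\G^b(K)\to\G^b(\bar F)$ is injective, as one sees by specializing to a $K$-point. So the base component of $Z(F)$ is $Y^\circ(F)$.

The group $\Gamma$ has cohomological dimension one, and its higher cohomology is torsion. The descent spectral sequence therefore shows that $L_\Q(Y^\circ(F))\to(L_\Q Z)(F)$ is injective on $\pi_1$ and bijective on higher homotopy groups. Hence the base component of $\mathcal A(F)$ is $A(F)$. Since $\mathcal A$ has torsion homotopy groups, its descent spectral sequence has only two columns. So $\pi_iA(F)\to(\pi_iA(\bar F))^\Gamma$ is surjective.

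\textbf{Step 2:} $\pi_iA(F)$ is generated by the images of the groups $\pi_iA(\A^1_K-\{a\})$, for $a\in K$. It suffices to prove this for the outer terms of \eqref{tors}. For $j\ge2$, Lemma \ref{glue} gives
\[
\pi_j(F)=\pi_j(K)\oplus\bigoplus_{a\in K}(\pi_j)_{-1}(K).
\]
This handles all terms except the torsion subgroup of $\R(F)$. Let $g$ be an element of this subgroup which is singular at $a$. By Lemma \ref{glue}, we can write $g=g'\gamma(t-a)$ with $\gamma\in\G_{-1}(K)$, where $g'$ has fewer singular points than $g$. By Lemma \ref{root}, $\gamma$ has finite order, and hence so does $g'$. We conclude by induction on the number of singular points.

\textbf{Step 3:} the image of $\pi_iA(\A^1_K-\{a\})$ in $\pi_iA(\bar F)$ is constant. Use the coordinate $s=t-a$. After subtracting a constant, we may assume that our class $\xi$ vanishes at $s=1$. By \eqref{tors}, such classes form an extension of $((\pi_i)_{-1}(K))_{\tors}$ by $(\pi_{i+1})_{-1}(K)\otimes\Q/\Z$. By \eqref{sq}, every element of either group dies after pullback along $s\mapsto s^m$ for some $m$. So the same holds for $\xi$. Since $s$ has all its roots in $\bar F$, the image of $\xi$ is zero.
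\end{proof}

\begin{prop}\label{suslin}
For every extension $K'/K$ of algebraically closed fields over $k$, the map $A(K)\to A(K')$ is an equivalence.
\end{prop}
\begin{proof}
We may assume that $K'/K$ has transcendence degree one, and we only need surjectivity on homotopy groups. Let $\alpha\in\pi_iA(K')$ be killed by $n$. It extends to a pointed map from the Moore space $M=S^i\cup_ne^{i+1}$.

Spread out the composite $M\to Y(K')$ to a pointed map $M\to Y(C)$, where $C$ is a smooth curve over $K$ with $K(C)\subset K'$. If $i=1$, we may assume that the resulting element of $\G(C)$ lies in $\R(C)$. For a closed valuation ring $V\supset K$ and $x\in C(V)$, we obtain a pointed map $M\to Y^\circ(V)$. It lifts uniquely to $A(V)$, since the space of pointed maps from $M$ to a rational anima is contractible. This gives classes $\alpha(x)\in\pi_iA(V)$, killed by $n$ and natural in $V$.

Let $\bar C$ be the smooth compactification of $C_{K'}$. Let $f\colon\bar C\to\Pp^1$ be a nonconstant function whose zeros and poles lie in $C_{K'}$. The sum
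\[
\sigma=\sum_{f(x)=t}\alpha(x)\in\pi_iA\bigl(\overline{K'(t)}\bigr)
\]
is Galois invariant. By Lemma \ref{inv}, it belongs to $\pi_iA(K')$.

Choose a valuation ring $V$ of $\overline{K'(t)}$ over $K'$ lying above $t=0$. The points $x$ extend to $C(V)$. By Lemma \ref{val}, the same identity holds in $\pi_iA(V)$. Reducing to the residue field, we find that $\sigma$ is the sum of $\alpha$ over the divisor of zeros of $f$. Likewise, $\sigma$ is the sum of $\alpha$ over the divisor of poles.

Thus $x\mapsto\alpha(x)$ induces a homomorphism on $\operatorname{Pic}^0(\bar C)$. This group is divisible and the image is killed by $n$, so the homomorphism is zero. Hence $\alpha(x)$ does not depend on $x\in C(K')$. Comparing the generic point with a $K$-point shows that $\alpha\in\pi_iA(K)$.
\end{proof}

To show that $Y^\circ$ defines an \emph{\'etale} motivic space, we need descent for the birational quotient.

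\begin{prop}\label{birdesc}
We have $\G^b(\bar F)^\Gamma=\G^b(K)$.
\end{prop}
\begin{proof}
The covering $Z\to Y$ gives an exact sequence of pointed sets
\[
\G(F)\to\G^b(\bar F)^\Gamma\xrightarrow{\ \partial\ }\pi_0Z(F)\to\pi_0Y(F).
\]
Since $\G^b(F)=\G^b(K)$, we must show that $\partial$ is trivial.

By Proposition \ref{suslin}, $\mathcal A$ is the constant sheaf on $A(K)$. Put $\Pi=\pi_1A(K)$, so that $\pi_0\mathcal A(F)=H^1(\Gamma,\Pi)$. The homotopy groups of $L_\Q Z$ are uniquely divisible, and its fundamental group is a union of $\Gamma$-stable uniquely divisible nilpotent subgroups. So $(L_\Q Z)(F)$ is connected, and $H^1(\Gamma,\Pi)\to\pi_0Z(F)$ is surjective.

The preimage $\Lambda$ of the base point is the orbit of $0$ under $\pi_1((L_\Q Z)(F))$. This group acts on $\tau_{\le1}\mathcal A=B\Pi$ by self-equivalences inducing the identity on $\Pi$, because $\R(\bar F)$ acts trivially on $\Pi$. Such self-equivalences are translations. Hence $\Lambda$ is a \emph{subgroup} of $H^1(\Gamma,\Pi)$.

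Let $\chi\in H^1(\Gamma,\Pi)$ have trivial image in $\pi_0Y(F)$. We show that $\chi\in\Lambda$. By Kummer theory, $\chi$ is a finite sum of classes
\[
\chi_a\in H^1(\A^1_K-\{a\},\Pi),\qquad a\in K.
\]
It suffices to show that each $\chi_a$ lies in $\Lambda$.

The class $\chi_a$ lifts to a section of the constant sheaf on $A(K)$, and so defines $y_a\in\pi_0Y(\A^1_K-\{a\})$. Over the fraction field of the henselization at $a$, the classes $\chi_a$ and $\chi$ agree. So $y_a$ is trivial there. By Nisnevich excision, $y_a$ extends to $\A^1_K$. As $Y(\A^1_K)\simeq Y(K)$ is connected, $y_a$ is trivial. Therefore the image of $\chi_a$ in $\pi_0Z(F)$ is $\partial\beta_a$ for some $\beta_a\in\G^b(\bar F)^\Gamma$.

Now $\chi_a$ dies over $F'=K((t-a)^{1/m})$ for some $m$, so $\beta_a$ lifts to $\G(F')$. But $F'$ is again a rational function field, and thus $\beta_a\in\G^b(F')=\G^b(K)$. Hence $\partial\beta_a$ is trivial, that is, $\chi_a\in\Lambda$.
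\end{proof}

\subsection{The rigid covering}

\begin{proof}[Proof of Theorem \ref{D}]
Let $\R'$ be the normal subsheaf of the \'etale fundamental sheaf of $Y$ consisting of the sections whose value at every geometric point lies in $\R$. Let $\B$ be the quotient, and let $\widetilde Y$ be the fiber of $Y\to B_{\et}\B$.

Let $V$ be a closed valuation ring with fraction field $K$. We have inclusions $\R(V)\subset\R'(V)\subset\G(V)\cap\R(K)=\R(V)$. Therefore
\[
\widetilde Y(V)=Y^\circ(V),\qquad\B(V)\subset\B(K)=\G^b(K).
\]
This proves (1).

Next we show that $\B$ is $\A^1$-invariant. Its sections are determined by their values at geometric points. So it suffices to show that any $\beta\in\B(\A^1_K)$, for $K$ algebraically closed, takes the same value at all points of $\A^1(K)$. Its value over $\overline{K(t)}$ is Galois invariant, hence constant by Proposition \ref{birdesc}. It is then equal to this constant over every valuation ring of $\overline{K(t)}$ containing $K[t]$, and so at every closed point.

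By \'etale descent, every $\B$-torsor on a smooth scheme $U$ has the same sections over $\A^1_U$ as over $U$. The fibers of $\widetilde Y(U)\to Y(U)$ are sets of sections of such torsors. So $\widetilde Y$ is $\A^1$-invariant.

By Proposition \ref{suslin} and the injectivity in Lemma \ref{val}, both maps $A(k)\to A(V)\to A(K)$ are equivalences. By the second part of Lemma \ref{val}, $\widetilde Y(k)\to\widetilde Y(V)$ is an isomorphism on $\Fl$-homology. Taking $V=K$ gives (2).

For (3), let $Q$ be the presheaf of complexes
\[
U\mapsto\operatorname{cone}\bigl(C_*(\widetilde Y(k),\Fl)\to C_*(\widetilde Y(U),\Fl)\bigr).
\]
We must show that it has no maps to any shift of $R\Gamma_{\et}(-,\Fl)$. Left Kan extend $Q$ to $k$-schemes of finite type. This does not change its value at a closed valuation ring, since such a ring is ind-smooth, and we have just seen that this value is zero.

Closed valuation rings form a conservative family of points for the $h$-topology \cite{GL}. So the extension of $Q$ is connective with vanishing $h$-homology sheaves. On the other hand, $R\Gamma_{\et}(-,\Fl)$ is a truncated $h$-sheaf \cite[\S10]{SV}. The claim follows.
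\end{proof}

\section{Application: $\A^1$-connected varieties}\label{s6}

\begin{prop}\label{last}
Let $k$ be algebraically closed and $W$ a pointed connected Nisnevich motivic space with $(\pi_1W)^b=1$. Then $Y=\Let W$ is connected and $\widetilde Y=Y$.
\end{prop}
\begin{proof}
The functor $\Let$ preserves connected objects \cite[\S3]{Mat25}. By functoriality of $\R$, the map $\pi_1W\to\G$ lands in $\R$. So the composite $W\to Y\to B_{\et}\B$ is trivial on Nisnevich fundamental sheaves. Its source is connected and its target is $1$-truncated, so it is nullhomotopic. Thus $W\to Y$ lifts to $\widetilde Y$.

Since $\widetilde Y$ is an \'etale motivic space, the lift extends to a section of $\widetilde Y\to Y$. A connected covering with a section is an equivalence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Corollary \ref{var}, Proposition \ref{last} applies to $W=\Lm X$. The \'etale sheaves $K(\Fl,n)$ are $\A^1$-invariant, so $H^*_{\et}(Y,\Fl)=H^*_{\et}(X,\Fl)$. The first claim is now Theorem \ref{D}(3).

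Let $k=\C$. The presheaf $U\mapsto\operatorname{Map}(U(\C),X(\C))$ is an \'etale motivic space \cite{DI}, and it receives a map from $X$. This gives the map $Y(\C)\to X(\C)$. By the first claim and Artin's comparison theorem, it is an isomorphism on $\Fl$-homology for every $\ell$.

Since $X$ is $\A^1$-connected, some dense open $U\subset X$ maps nullhomotopically to $\Lm X$. Then $U(\C)\to X(\C)$ is both nullhomotopic and surjective on fundamental groups. So $X(\C)$ is simply connected.

By \eqref{hom}, the induced map $A(\C)\to t(X(\C))$ is an isomorphism on $\Fl$-homology for every $\ell$. Both sides are nilpotent with torsion homotopy groups, so the map is an equivalence. Finally, replacing a Fitting anima $W$ by $tW$ does not change the space of pointed maps from a Moore space. This proves the claim about homotopy with finite coefficients.
\end{proof}

The proof identifies $A(\C)$ with $t(X(\C))$. So \eqref{tors} gives the following.

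\begin{cor}
Let $X$ be a smooth $\A^1$-connected complex variety and $Y=\Let X$. For every $i\ge1$ there is an exact sequence
\[
0\to\pi_{i+1}Y(\C)\otimes\Q/\Z\to\pi_{i+1}(X(\C);\Q/\Z)\to(\pi_iY(\C))_{\tors}\to0.
\]
In particular, $\pi_1Y(\C)$ is a central extension of a uniquely divisible locally nilpotent group by a quotient of $H_2(X(\C),\Q/\Z)$.
\end{cor}

\end{document}
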